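\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}
\newcommand{\sEnd}{\underline{\End}}
\newcommand{\tExt}{\widehat{\Ext}{}}
\newcommand{\tH}{\widehat{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ot}{\otimes}

\title[Hochschild varieties and defect groups]{The Hochschild variety of a block and the group algebra of its defect group}
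\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A stable equivalence of Morita type between two blocks matches their local blocks, point by point on the spectrum of Hochschild cohomology. We prove that two matched nilpotent local blocks are Morita equivalent. For odd $p$, it follows that the equivalence preserves the group algebra of a $p$-central defect group. Using Alperin's weight conjecture, we extend this to a larger class, which contains all blocks with abelian hyperfocal subgroup.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $G$ be a finite group. The additive decomposition
$$HH^*(kG)\cong\bigoplus_{g}H^*(C_G(g),k),$$
with $g$ running over class representatives, computes an invariant of the algebra $kG$ from centralizers in $G$. Liu and Zhou \cite{LZ} expressed the cup product and the Batalin-Vilkovisky operator in these terms, and showed that $H^*(G,k)$ is a BV subalgebra. One would like to go in the opposite direction, and recover local subgroups from the algebra alone. For a block $B$ of $kG$, the basic question of this kind is whether the module category of $B$ determines a defect group $D$.

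This is the blockwise modular isomorphism problem of Navarro and Sambale \cite{NS}. It contains the modular isomorphism problem for $p$-groups, which has a negative answer for $p=2$ (\cite{GMR}) and is open for odd $p$. The part which belongs to block theory is therefore the following question: \emph{does $B$ determine the algebra $kD$?}

The order, the exponent and the rank of $D$ are known to be Morita invariants. Navarro and Sambale recovered $D$ when $|D|\leq p^3$, and, over a valuation ring of characteristic zero, when $D$ is metacyclic. They also record Bessenrodt's question whether $kG$ detects abelian Sylow $p$-subgroups. Over a valuation ring, nilpotent blocks are settled by Puig \cite{Puig99} and Roggenkamp and Scott \cite{RS}. Over $k$, Zhang and Zhou \cite{ZZ} have recently shown that nilpotency of a block is a Morita invariant.

Our goal is to answer the question for large classes of non-abelian defect groups. We only assume that two blocks $B$ and $B'$, with defect groups $D$ and $D'$, are stably equivalent of Morita type over $k$. This covers Morita and derived equivalences (\cite{Rickard}), and we impose no condition on vertices or sources. For odd $p$, we construct a bijection between the classes of maximal elementary abelian subgroups of the two fusion systems, such that
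$$kC_D(E)\cong kC_{D'}(E')$$
for fully centralized representatives (Theorem \ref{maximal}). In particular,
$$kD\cong kD'$$
if $D$ is $p$-central, that is, if all its elements of order $p$ are central (Corollary \ref{pcentral}). Almost all $p$-groups are $p$-central, in the sense of Henn and Priddy \cite{HP}. More generally, we obtain $kD\cong kD'$ whenever the local block at $\Omega_1(Z(D))$ is nilpotent, for example whenever the hyperfocal subgroup is abelian (Theorem \ref{general}). Only this extension uses Alperin's weight conjecture, whose proof appears in the preprint \cite{OAI}. We do not settle the question for arbitrary blocks.

The difficulty is that a general bimodule has no useful Brauer construction. We replace it as follows. Linckelmann \cite{Lin10} proved that the block analogue of the subalgebra $H^*(G,k)$ accounts for all of $HH^*(B)$ modulo nilpotent elements. So each point of the spectrum of $HH^*(B)$ carries a block of a centralizer. After adjoining an auxiliary cyclic factor to $G$, the basic algebra of this local block becomes a \emph{stable} endomorphism algebra, and can be transported to $B'$. We then tensor with the dual of the image of a simple module, and cut out a summand of rank one.

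Three older ideas enter the argument. Benson \cite{Ben95} showed that a module whose variety is a line is stably induced from the stabilizer of the line. Tensoring with the dual of the image of the trivial module is familiar from stable equivalences between $p$-group algebras (cf.\ \cite{Lin96}). Our use of traces is modelled on that of Benson and Carlson \cite{BC}.

\medskip
The plan is as follows. Section 2 explains how a cohomology class splits a periodic module, and Section 3 recalls what we need about varieties. In Section 4 we study modules concentrated at one point. Section 5 compares the local blocks; up to there, $p$ is arbitrary.

We deduce the results on defect groups in Sections 6 and 7. The last section treats a family of metacyclic groups.

\section{How to split a module by a cohomology class?}

All modules are finite dimensional. We write $\ot$ for $\ot_k$, $\simeq$ for isomorphism in a stable module category, and $\sEnd$ for stable endomorphisms. Throughout, $\Gamma=\langle z\rangle$ is a group of order $p$, and $y$ is a generator of $H^2(\Gamma,k)$.

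A $k\Gamma$-module with zero Tate cohomology is projective. Hence a $k\Gamma$-homomorphism is a stable isomorphism if and only if it is bijective on Tate cohomology. An endomorphism of a $k\Gamma$-module which factors through a projective module is a relative trace from the trivial subgroup, and so has trace zero. Thus a stable endomorphism $f$ has a well defined trace $\tr(f)\in k$, which is invariant under stable isomorphisms. Since $\tr(f^p)=\tr(f)^p$, this trace vanishes when $f$ is stably nilpotent.

Let $X$ be a $k[G\times\Gamma]$-module which is projective over $kG$. The functor $\Hom_G(X,-)$, with values in $k\Gamma$-modules, is exact and preserves projectives. Tensoring $X$ with a complete $k\Gamma$-resolution of $k$ gives a complete resolution of $X$. Therefore
\begin{equation}\label{tate}
\tExt^*_{G\times\Gamma}(X,U)\cong\tH^*(\Gamma,\Hom_G(X,U)),
\end{equation}
and $y$ acts invertibly on these groups.

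\begin{Def}\label{fitting}
(i) Let $T$ be a $k[G\times\Gamma]$-module which is projective over $kG$, and let $\eta\in\Ext^{2n}_{G\times\Gamma}(T,T)$ with $n>0$. Then $y^{-n}\eta\in\sEnd(T)$. Fitting's lemma gives a stable decomposition of $T$ into a summand on which $y^{-n}\eta$ is invertible and one on which it is nilpotent. We denote the first by $T_\eta$, and choose it without nonzero projective summands. The corresponding idempotent of $\sEnd(T)$ is a polynomial in $y^{-n}\eta$.

(ii) Let $X$ be as in \eqref{tate}, and let $\eta\in\Ext^{2n}_{G\times\Gamma}(U,U)$. Applying $\Hom_G(X,-)$ gives a self-extension of the $k\Gamma$-module $\Hom_G(X,U)$, which we also call $\eta$. So (i), for the trivial group, defines $\Hom_G(X,U)_\eta$. We put
$$\langle X,\eta\rangle=\tr\big(y^{-n}\eta\mid\Hom_G(X,U)\big)\in k.$$
\end{Def}

A natural transformation between exact functors intertwines the images of an extension class. So the constructions in (ii) are preserved by stable isomorphisms which come from transformations natural in $U$.

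\begin{Lem}\label{polynomial}
Let $X_\lambda$ $(\lambda\in k)$ be $k[G\times\Gamma]$-modules with the same underlying projective $kG$-module. Suppose that the action of $z$ is polynomial in $\lambda$. Then $\langle X_\lambda,\eta\rangle$ is a polynomial function of $\lambda$.
\end{Lem}

\begin{proof}
The $X_\lambda$ are the specializations of a module $X_R$ over $R[G\times\Gamma]$, where $R=k[\lambda]$. Represent $\eta$ by an exact sequence and apply $\Hom_{RG}(X_R,-\ot R)$. We get an exact sequence of $R\Gamma$-modules which are free over $R$. Let $H$ be its end term. The sequence defines a class in
$$H^{2n}(\Gamma,\End_R(H))=y^n\cdot\tH^0(\Gamma,\End_R(H)).$$
Write this class as $y^n\theta$ with $\theta\in\End_{R\Gamma}(H)$. The construction commutes with specialization, so $\tr_R(\theta)\in R$ is the required polynomial.
\end{proof}

\section{Reminder on varieties}

For a finite group $L$, let $V_L$ be the maximal ideal spectrum of $H^{ev}(L,k)$, and let $V_L(X)$ be the variety of a $kL$-module $X$. Scalars act with weight $n$ in degree $2n$. For $E$ elementary abelian, $V_E^+$ is the set of points which come from no proper subgroup. We use the following results of Quillen, Avrunin and Scott, and Carlson; see \cite[Chapter 5]{Benson}.

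\begin{itemize}
\item Every point of $V_L$ comes from a pair $(E,v)$ with $v\in V_E^+$. This pair is unique up to conjugacy, and its stabilizer is $C_L(E)$.
\item For $L_0\leq L$, the map $V_{L_0}\to V_L$ is finite. The variety of a restricted module is the inverse image of the original variety, and that of an induced module is the image. A module is projective if and only if its variety is $\{0\}$.
\item If $V_L(X)$ is the union of two closed cones meeting in $\{0\}$, then $X$ decomposes accordingly. If the varieties of two modules meet in $\{0\}$, there is no nonzero stable map between them.
\item A class which vanishes on $V_L(X)$ acts nilpotently on $X$.
\item The variety $V_E(X)$ corresponds to the rank variety of $X$ in $J(kE)/J(kE)^2$.
\end{itemize}

Now let $B=kGb$ be a block with defect group $D\neq1$ and fusion system $\F$. We refer to \cite{AKO,Lin18} for Brauer pairs and fusion systems. Let $\V(B)$ be the maximal ideal spectrum of $HH^{ev}(B)$. The \emph{support} of a $B$-module $X$ is the support of $\Ext_B^*(X,X)$ in $\V(B)$. A \emph{triple} $(E,e,v)$ for $B$ consists of a $b$-Brauer pair $(E,e)$ with $E$ elementary abelian, together with a point $v\in V_E^+$.

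\begin{Prop}[Linckelmann]\label{strata}
There are finite maps $\pi_{E,e}:V_E\to\V(B)$, compatible with scalars, conjugation and inclusions of Brauer pairs, which have the following properties.
\begin{itemize}
\item[(a)] The map $(E,e,v)\mapsto\pi_{E,e}(v)$ is a bijection from the set of conjugacy classes of triples to $\V(B)$.
\item[(b)] Let $(E,e,v)$ be a triple and $X$ a $kG$-module. Then $\pi_{E,e}(v)$ lies in the support of $bX$ if and only if $v\in V_E(eX)$.
\end{itemize}
\end{Prop}

\begin{proof}
By \cite{Lin10}, the canonical embedding of block cohomology in $HH^*(B)$ is an isomorphism modulo nilpotent elements. Part (a) is then the stratification of \cite{Lin02}. It is also proved there that the support of $bX$ is the image of $V_D(iX)$, where $i$ is a source idempotent.

We translate this into (b). If a primitive idempotent $j\in(kG)^E$ is not local, then $jX$ is projective relative to a proper subgroup of $E$, and $V_E(jX)$ misses $V_E^+$. So $v\in V_E(eX)$ if and only if $v\in V_E(jX)$ for some local $j$ associated with $e$. For a subpair $(E,e)$ of the maximal pair defined by $i$, every local point of $E$ occurring in $i$ is associated with $e$. If $E$ is fully centralized, all local points associated with $e$ occur in $i$ (\cite[Section 8.7]{Lin18}). Together with (a), this gives (b).
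\end{proof}

If $x\in\V(B)$ corresponds to $(E,e,v)$, we call $B_x=kC_G(E)e$ the \emph{local block} at $x$. We may choose $E\leq D$ fully centralized. Then $B_x$ has defect group $C_D(E)$ and fusion system $C_\F(E)$. The irreducible components of $\V(B)$ correspond to the classes of maximal elementary abelian Brauer pairs.

From now on, $B'=kG'b'$ is a second block, with defect group $D'$ and fusion system $\F'$, which is \emph{stably equivalent of Morita type} to $B$. This means that there are bimodules ${}_{B'}M_B$ and ${}_BN_{B'}$, projective on either side, such that
$$N\ot_{B'}M\cong B\oplus\Pi,\qquad M\ot_BN\cong B'\oplus\Pi'$$
with $\Pi$ and $\Pi'$ projective bimodules. Put $\Phi=M\ot_B-$ and $\Psi=N\ot_{B'}-$. The cokernel of the Cartan matrix of $B$ has exponent $|D|$, and it is the Grothendieck group of the stable category. Hence $|D|=|D'|$.

In positive degrees there is a multiplicative isomorphism $HH^*(B)\to HH^*(B')$, $\zeta\mapsto\zeta'$, characterized by $1_M\ot\zeta=\zeta'\ot1_M$ (cf.\ \cite{PZ}). Since the centers of blocks are local, it identifies $\V(B)$ with $\V(B')$. We write $\V$ for both. \emph{Each $x\in\V$ thus has two local blocks, $B_x$ and $B'_x$.}

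\section{Modules concentrated at a point}

The functors $\Phi$ and $\Psi$ also act on modules over $B\ot k\Gamma$ and $B'\ot k\Gamma$. They need not be stable equivalences there, but the following weaker statement is enough. Call a $k[G\times\Gamma]$-module \emph{biprojective} if it is projective over both $kG$ and $k\Gamma$.

\begin{Lem}\label{transport}
Let $X$ and $U$ be $B\ot k\Gamma$-modules, with $X$ biprojective. Then $\Phi X$ is biprojective, and
$$\Phi:\Hom_G(X,U)\longrightarrow\Hom_{G'}(\Phi X,\Phi U)$$
is a stable isomorphism of $k\Gamma$-modules. In particular, $\sEnd(X)\cong\sEnd(\Phi X)$. Moreover, $\Psi\Phi X\simeq X$.
\end{Lem}

\begin{proof}
The first assertion holds because $M$ is projective on either side. The module $\Pi\ot_BU$ is a summand of a sum of copies of $B\ot U$, where $G$ acts on the first factor and $\Gamma$ on the second. So $\Pi\ot_BX$ is projective, which gives the last assertion. Also
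$$\Hom_G(X,B\ot U)\cong X^*\ot U$$
is projective over $k\Gamma$. It follows that $\Psi\Phi$ induces a stable isomorphism on $\Hom_G(X,U)$. In the same way, $\Phi\Psi$ induces one on $\Hom_{G'}(\Phi X,\Phi U)$. The map induced by $\Psi$ on the latter module therefore has both a left and a right stable inverse, and the claim for $\Phi$ follows. For endomorphism algebras, apply \eqref{tate}.
\end{proof}

Fix a nonzero point $x\in\V$ and a triple $(E,e,v)$ for it. Put $C=C_G(E)$ and $A=B_x=kCe$. We identify $V_\Gamma$ with $k$ by means of $y$. Let $\ell\subseteq V_{C\times\Gamma}$ be the line through the image of $(v,1)$. Finitely many other lines of $V_{C\times\Gamma}$ have the same image as $\ell$ in $V_{G\times\Gamma}$. Let $\Sigma$ be the union of these lines and $\{0\}$.

The smallest subgroup $\widetilde E\leq E\times\Gamma$ from which $(v,1)$ comes projects onto $E$. So its centralizer is $C\times\Gamma$, and $(\widetilde E,e,(v,1))$ is a triple for $B\ot k\Gamma$. The embedding of block cohomology is compatible with direct products, so the point of this triple is
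$$(x,1)\in\V\times V_\Gamma=\V(B\ot k\Gamma).$$

\begin{Def}
A $B\ot k\Gamma$-module is \emph{concentrated at $x$} if its support is contained in the line through $(x,1)$.
\end{Def}

By Proposition \ref{strata}, the variety of such a module in $V_{G\times\Gamma}$ lies in the image of $\ell$. So the module is biprojective. By Lemma \ref{transport}, $\Phi$ preserves its Tate self-extensions, and this is compatible with the actions of $HH^{>0}(B)$ and $y$. Hence $\Phi$, and likewise $\Psi$, preserves the property of being concentrated at $x$.

The next lemma is a form of Benson's theorem \cite{Ben95}. Induction and restriction are between $C\times\Gamma$ and $G\times\Gamma$.

\begin{Lem}\label{local}
\begin{itemize}
\item[(a)] Let $X$ be concentrated at $x$. Then $\Res X=X_\ell\oplus X_\Sigma$, where $X_\ell$ is an $A\ot k\Gamma$-module with variety in $\ell$, and $X_\Sigma$ has variety in $\Sigma$. The canonical map $\Ind X_\ell\to X$ is a stable isomorphism, and $\sEnd(X_\ell)\cong\sEnd(X)$.
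\item[(b)] Let $W$ be an $A\ot k\Gamma$-module with variety in $\ell$. Then $X=b\Ind W$ is concentrated at $x$, and $X_\ell\simeq W$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $W$ be any $k[C\times\Gamma]$-module with variety in $\ell$. Mackey's formula gives $\Res\Ind W=W\oplus W_1$. We claim that the variety of $W_1$ does not contain $\ell$. Otherwise, for some $g\notin C$, a point of an elementary abelian subgroup of $(C\cap{}^gC)\times\Gamma$ would be conjugate to $(v,1)$ in $C\times\Gamma$, and to a multiple of $({}^gv,1)$ in ${}^gC\times\Gamma$. The second coordinate forces the scalar to be $1$. The subgroups $\widetilde E$ and ${}^g\widetilde E$ are central in the respective groups. So $g$ fixes the pair $(\widetilde E,(v,1))$, whence $g\in C$, a contradiction. By adjunction, the claim gives $\sEnd(W)\cong\sEnd(\Ind W)$.

(a) The variety of $\Res X$ lies in $\ell\cup\Sigma$, which gives a decomposition $X_\ell\oplus X_\Sigma$. Let $f\neq e$ be a block of $kC$. Then $(E,f,v)$ is not conjugate to $(E,e,v)$, so $fX_\ell$ is projective by Proposition \ref{strata}. We may therefore assume that $X_\ell=eX_\ell$.

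After restriction, the map $\Ind X_\ell\to X$ is the inclusion on the summand $X_\ell$. By the claim, the variety of its restricted cone does not contain $\ell$. But the variety of the cone itself lies in the image of $\ell$. So the cone is projective.

(b) The variety of $\Ind W$ lies in the image of $\ell$. By the claim, for a block $f$ of $kC$, the variety of $f\Res\Ind W$ can contain $\ell$ only if $f=e$. Apply Proposition \ref{strata} to each block of $G\times\Gamma$. It shows that $(1-b)\Ind W$ is projective and that $b\Ind W$ is concentrated at $x$. The claim also gives $X_\ell\simeq W$.
\end{proof}

We now construct such modules. In terms of rank varieties, the line through $(v,1)$ is spanned by $z-1-t$ for some $t\in J(kE)$. The element $t$ is central in $kC$, and $t^p=0$. Put
$$z_0=z(1+t)^{-1},\qquad\Gamma_0=\langle z_0\rangle.$$
Then $k[C\times\Gamma]=k[C\times\Gamma_0]$ as algebras, and $z_0-1$ spans the same line. In particular, a module with variety $\ell$ is not projective over $k\Gamma_0$.

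For a primitive idempotent $j\in A$, let $P_j$ be the module $Aj$ with $z$ acting as $1+t$. It is a summand of the module induced from $k[E\times\Gamma]/(z_0-1)$, so its variety lies in $\ell$. The group $\Gamma$ acts trivially on $\End_C(P_j)$. Hence \eqref{tate} gives
\begin{equation}\label{endP}
\sEnd_{C\times\Gamma}(P_j)\cong(jAj)^{op}.
\end{equation}

\begin{Lem}\label{deform}
Let $W$ be an $A\ot k\Gamma$-module with variety in $\ell$. For $\lambda\in k$, let $W_\lambda$ be the $A$-module $W$ with the action of $z_0$ replaced by that of $1+\lambda(z_0-1)$. Then every $W_\lambda$ has variety in $\ell$, and $W_0$ is a direct sum of modules $P_j$.
\end{Lem}

\begin{proof}
Since $W$ is projective over $A$, the assertions about $W_0$ are clear. Let $\lambda\neq0$. It suffices to restrict to the groups $E_1\times\Gamma$, with $E_1$ elementary abelian and $E\leq E_1\leq C$. As $\widetilde E$ is central, the rank variety of $W$ on such a group lies in the line spanned by $z_0-1$. The module $W_\lambda$ is the twist of $W$ by the algebra automorphism which fixes $kE_1$ and multiplies $z_0-1$ by $\lambda$. This automorphism preserves that line.
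\end{proof}

\section{The comparison of the local blocks}

We keep the nonzero point $x$, and use primes for the objects of Section 4 attached to $B'$. Thus $A'=B'_x=kC'e'$. The number of isomorphism classes of simple modules is denoted by $l(-)$.

Choose $\xi\in H^{2n}(C\times\Gamma,k)$, with $n>0$, which vanishes on $\Sigma$ and takes the value $1$ at $(v,1)$. Let $S$ be a simple $A$-module, with $\Gamma$ acting trivially. Apply the exact functor $\Phi(b\Ind-)$ to $S$ and to its self-extension $\xi\cdot1_S$. We obtain
$$Y_S=\Phi(b\Ind S),\qquad\eta_S\in\Ext^{2n}_{G'\times\Gamma}(Y_S,Y_S).$$
We use the same notation for their restrictions to $C'\times\Gamma$.

\begin{Lem}\label{test}
Let $X$ be a $B\ot k\Gamma$-module concentrated at $x$, and put $W=(\Phi X)_{\ell'}$. Then
$$\Hom_{C'}(W,Y_S)_{\eta_S}\simeq\Hom_C(X_\ell,S),\qquad\langle W,\eta_S\rangle=\dim\Hom_C(X_\ell,S)\cdot1_k.$$
\end{Lem}

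\begin{proof}
Lemmas \ref{local} and \ref{transport}, with Frobenius reciprocity, give
$$\Hom_{C'}(W,Y_S)\simeq\Hom_{G'}(\Phi X,Y_S)\simeq\Hom_G(X,\Ind S)\cong\Hom_C(X_\ell,S)\oplus\Hom_C(X_\Sigma,S).$$
These maps are natural when $S$ is replaced by an arbitrary $k[C\times\Gamma]$-module. So they take $y^{-n}\eta_S$ to $y^{-n}\xi$.

The class $\xi-y^n$ vanishes on $\ell$, and $\xi$ vanishes on $\Sigma$. By \eqref{tate}, the endomorphism $y^{-n}\xi-1$ of the first summand is nilpotent on Tate cohomology. By Fitting's lemma it is stably nilpotent. For the same reason, $y^{-n}\xi$ is stably nilpotent on the second summand. Both formulas follow.
\end{proof}

\begin{Lem}\label{numbers}
Let $j$ be a primitive idempotent of $A$, and put $W=(\Phi(b\Ind P_j))_{\ell'}$. Write $W\cong\bigoplus_{j'}(A'j')^{m_{jj'}}$ as an $A'$-module, where $j'$ runs over the primitive idempotents of $A'$ up to conjugacy. Then
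\begin{equation}\label{matrix}
\dim(jS)\cdot1_k=\sum_{j'}m_{jj'}\langle P'_{j'},\eta_S\rangle.
\end{equation}
Consequently, $l(B_x)=l(B'_x)$.
\end{Lem}

\begin{proof}
Consider the family $W_\lambda$ of Lemma \ref{deform}. The module $X=\Psi(b'\Ind W_\lambda)$ is concentrated at $x$, and $(\Phi X)_{\ell'}\simeq W_\lambda$. So $\langle W_\lambda,\eta_S\rangle\in\mathbb{F}_p$ for every $\lambda$, by Lemma \ref{test}. This function of $\lambda$ is a polynomial by Lemma \ref{polynomial}, and hence is constant. Its values at $1$ and at $0$ are the two sides of \eqref{matrix}.

As $j$ and $S$ vary, the left hand side of \eqref{matrix} is an identity matrix of size $l(A)$. The right hand side has rank at most $l(A')$. Thus $l(A)\leq l(A')$, and equality follows by symmetry.
\end{proof}

Suppose now that $A$ and $A'$ are both nilpotent, with defect groups $Q$ and $Q'$. By Puig's theorem \cite{Puig88}, they are matrix algebras over $kQ$ and $kQ'$. Choose primitive idempotents $j\in A$ and $j'\in A'$, and identify $jAj=kQ$ and $j'A'j'=kQ'$. Let $S$ be the simple $A$-module. We compare $kQ$ with $kQ'$ in three steps.

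\medskip
{\it The first step.} We pass to a $p$-group. Put $L=Q'\times\Gamma'_0$, so that $j'A'j'\ot k\Gamma=kL$. With $W$ as in Lemma \ref{numbers}, consider the $kL$-modules
$$\widetilde W=j'W,\qquad\widetilde Y=j'Y_S.$$
Let $\eta\in\Ext^{2n}_L(\widetilde Y,\widetilde Y)$ be the image of $\eta_S$. The module $\widetilde W$ is free over $kQ'$. From \eqref{endP}, Lemmas \ref{transport} and \ref{local}, and the Morita equivalence given by $j'$, we get
\begin{equation}\label{one}
\sEnd_L(\widetilde W)\cong(kQ)^{op}\cong kQ.
\end{equation}
In particular $W$ is not projective, so its variety is $\ell'$. Over $k\Gamma'_0$, the module $W$ is a sum of copies of $\widetilde W$. Hence $\widetilde W$ is not projective over $k\Gamma'_0$.

Since $1+t'\in kC'$, the elements $z$ and $z'_0$ act in the same way on $\Hom_{C'}(W,Y_S)\cong\Hom_{Q'}(\widetilde W,\widetilde Y)$. We identify $\Gamma$ with $\Gamma'_0$ by $z\mapsto z'_0$, and apply Section 2 to the group $L$. As $\Hom_C(P_j,S)=k$, Lemma \ref{test} gives
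\begin{equation}\label{two}
\Hom_{Q'}(\widetilde W,\widetilde Y)_\eta\simeq k.
\end{equation}

Finally, evaluation at $j'$ is a natural isomorphism $\Hom_{C'}(P'_{j'},Y_S)\to\widetilde Y$. It takes the action of $z$ to that of $z'_0$. Formula \eqref{matrix} now has a single term on the right, and its left hand side is $1$. Therefore
\begin{equation}\label{three}
d:=\tr\big(y^{-n}\eta\mid\Res^L_{\Gamma'_0}\widetilde Y\big)\neq0.
\end{equation}

\medskip
{\it The second step.} We construct a module of rank one. Let
$$T=\widetilde W\ot\widetilde Y^*,$$
with the diagonal action of $L$. It is free over $kQ'$. The dual class $\eta^*$ gives a self-extension $1\ot\eta^*$ of $T$. Put $\theta=y^{-n}(1\ot\eta^*)\in\sEnd_L(T)$, and let $T_\eta$ be the summand of Definition \ref{fitting} on which $\theta$ is invertible.

The isomorphism $\Hom_{Q'}(T,k)\cong\Hom_{Q'}(\widetilde W,\widetilde Y)$ is natural in $\widetilde Y$. So \eqref{two} gives $\Hom_{Q'}(T_\eta,k)\simeq k$. In other words, the module of coinvariants $(T_\eta)_{Q'}$ is the sum of $k$ and a free $k\Gamma'_0$-module.

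The free part is zero. Indeed, the sum of the elements of $Q'$ induces an injection $(T_\eta)_{Q'}\to T_\eta$. If the free part were nonzero, the sum of the elements of $L$ would act nontrivially on $T_\eta$. Then $T_\eta$ would have a free $kL$-summand, contrary to its choice.

Thus $T_\eta$ is free of rank one over $kQ'$, and $\End_{Q'}(T_\eta)\cong kQ'$. By \eqref{tate},
\begin{equation}\label{four}
\sEnd_L(T_\eta)=\tH^0(\Gamma'_0,\End_{Q'}(T_\eta))\ \text{ is a quotient of a subalgebra of }kQ'.
\end{equation}

\medskip
{\it The third step.} For $f\in\sEnd_L(\widetilde W)$, the element $f\ot1$ commutes with $\theta$, and hence with the idempotent which defines $T_\eta$. So we have an algebra homomorphism
$$\varphi:\sEnd_L(\widetilde W)\longrightarrow\sEnd_L(T_\eta).$$
We show that it is injective.

Let $\varphi(f)=0$. Then $(f\ot1)\theta^q=0$ for a sufficiently large power $q$ of $p$. Equivalently, $f\ot(\eta^*)^q$ vanishes in $\tH^{2nq}(L,\End_k(\widetilde W)\ot\End_k(\widetilde Y^*))$. Apply the trace map to the second tensor factor. We obtain $f\circ c=0$, where
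$$c=y^{-nq}\tr(\eta^q)\cdot1_{\widetilde W}\in\sEnd_L(\widetilde W),\qquad\tr(\eta^q)\in H^{2nq}(L,k).$$
By \eqref{three}, the restriction of $c$ to $\Gamma'_0$ is multiplication by the nonzero scalar $d^q$. Since $\widetilde W$ is not projective over $k\Gamma'_0$, the element $c$ is not nilpotent. The algebra \eqref{one} is local, so $c$ is a unit. Hence $f=0$.

\medskip
These three steps give the main result of this section.

\begin{Thm}\label{main}
Let $p$ be any prime, and let $B$ and $B'$ be blocks which are stably equivalent of Morita type. Let $x$ be a nonzero point of their common Hochschild variety. If $B_x$ and $B'_x$ are nilpotent, with defect groups $Q$ and $Q'$, then $kQ\cong kQ'$ as $k$-algebras. Equivalently, $B_x$ and $B'_x$ are Morita equivalent.
\end{Thm}

\begin{proof}
By \eqref{one}, the injectivity of $\varphi$, and \eqref{four},
$$|Q|\leq\dim\sEnd_L(T_\eta)\leq|Q'|.$$
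Exchanging $B$ and $B'$ gives $|Q'|\leq|Q|$. So both inequalities are equalities. The first equality says that $\varphi$ is an isomorphism. The second says that the subquotient in \eqref{four} is $kQ'$ itself.
\end{proof}

All local blocks of the group algebra of a $p$-group are nilpotent. So we get the following invariant for the modular isomorphism problem, at every prime.

\begin{Cor}
Let $P$ and $P'$ be finite $p$-groups with $kP\cong kP'$. For each elementary abelian subgroup $E\leq P$, there is an elementary abelian subgroup $E'\leq P'$ with $kC_P(E)\cong kC_{P'}(E')$.
\end{Cor}

\section{The maximal elementary abelian subgroups}

From now on $p$ is odd. In this case the hypothesis of Theorem \ref{main} holds at a general point of each component, by the following standard observation.

\begin{Lem}\label{generic}
If $(E,e)$ is maximal among the elementary abelian $b$-Brauer pairs, then $e$ is nilpotent.
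\end{Lem}

\begin{proof}
Take $E\leq D$ fully centralized. By maximality, $\Omega_1(C_D(E))=E$. So every automorphism of a subgroup $R$ in the fusion system $C_\F(E)$ is trivial on $\Omega_1(R)$. As $p$ is odd, a $p'$-automorphism with this property is trivial (\cite[Theorem 5.3.10]{Gor}).
\end{proof}

Up to conjugacy, these pairs correspond to the fully centralized maximal elementary abelian subgroups of $D$, taken up to $\F$-conjugacy.

\begin{Thm}\label{maximal}
Let $p$ be odd, and let $B$ and $B'$ be blocks which are stably equivalent of Morita type. There is a bijection $E\mapsto E'$ between the fully centralized maximal elementary abelian subgroups of $D$ and of $D'$, taken up to conjugacy in $\F$ and $\F'$, such that
$$E\cong E'\qquad\text{and}\qquad kC_D(E)\cong kC_{D'}(E').$$
\end{Thm}

\begin{proof}
Both sets index the irreducible components of $\V$, and the rank of a subgroup is the dimension of its component. Let $E$ and $E'$ index the same component. The images of $V_E^+$ and $V_{E'}^+$ contain dense open subsets of it, so they have a point $x$ in common. By Lemma \ref{generic}, the blocks $B_x$ and $B'_x$ are nilpotent. Their defect groups are $C_D(E)$ and $C_{D'}(E')$, and Theorem \ref{main} applies.
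\end{proof}

\begin{Cor}\label{pcentral}
Let $p$ be odd, and let $B$ and $B'$ be Morita equivalent, derived equivalent, or stably equivalent of Morita type. If $D$ is $p$-central, then so is $D'$, and $kD\cong kD'$.
\end{Cor}

\begin{proof}
Take $E=\Omega_1(D)$ in Theorem \ref{maximal}. Then $kD\cong kC_{D'}(E')$. Since $|D|=|D'|$, we have $C_{D'}(E')=D'$. The subgroup $E'$ is thus central and maximal elementary abelian, so it equals $\Omega_1(D')$.
\end{proof}

\begin{Rem}
(1) In particular, $D$ and $D'$ have the same minimal number of generators, the same number of conjugacy classes, and isomorphic abelianizations. The case of abelian $D$ shows that having abelian defect groups is invariant under these equivalences.

(2) The algebra $kD$ is itself a block. So, for $p$-central groups of odd order, the blockwise modular isomorphism problem is equivalent to the modular isomorphism problem over $k$.
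\end{Rem}

\section{The nilpotent locus}

To use Theorem \ref{main} at special points, we must know that nilpotency passes from $B_x$ to $B'_x$. In this section we use the blockwise Alperin weight conjecture, proved in \cite{OAI}. We need it in the following form (see \cite[Section 1]{KLLS}). If a block $A$ has fusion system $\E$ and K\"ulshammer-Puig classes $\alpha_R$, then
\begin{equation}\label{awc}
l(A)=\sum_R\mathbf{z}\big(k_{\alpha_R}\Out_\E(R)\big).
\end{equation}
Here $R$ runs over the $\E$-classes of $\E$-centric subgroups, and $\mathbf{z}$ counts the simple projective modules.

\begin{Lem}\label{weights}
Let $(E,e)$ be maximal among the elementary abelian $b$-Brauer pairs for which $e$ is not nilpotent. Then $l(kC_G(E)e)\geq2$.
\end{Lem}

\begin{proof}
Take $E\leq D$ fully centralized, and put $Q=C_D(E)$ and $\E=C_\F(E)$. Let $R$ be $\E$-centric, so that $E\leq R$.

We first show that a nontrivial $p'$-element $\sigma\in\Aut_\E(R)$ fixes no element $u\in R\setminus E$ of order $p$. Otherwise, Thompson's $A\times B$ lemma (\cite[Theorem 5.3.4]{Gor}) shows that $\sigma$ acts nontrivially on $C_R(u)$. It centralizes $E\langle u\rangle$. So the block belonging to $E\langle u\rangle$ is not nilpotent, against the maximality of $(E,e)$.

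By \cite[Theorem 5.3.13]{Gor}, the group $R$ has a characteristic subgroup $K$ of exponent $p$ on which every nontrivial $p'$-automorphism acts nontrivially. Suppose that $\Aut_\E(R)$ contains an elementary abelian subgroup of order $r^2$, for a prime $r\neq p$. Then $K$ is generated by the fixed points of the nontrivial elements of this subgroup (\cite[Theorem 5.3.16]{Gor}). Hence $K\leq E$, which is impossible because $\E$ centralizes $E$. So, for $r\neq p$, the Sylow $r$-subgroups of $\Out_\E(R)$ are cyclic or generalized quaternion. It follows that $H^2(\Out_\E(R),k^\times)=0$, and all the classes in \eqref{awc} are trivial.

If the $p'$-group $\Out_\E(Q)$ is nontrivial, then $Q$ contributes at least $2$ to \eqref{awc}. Otherwise it contributes $1$, and we need one more nonzero term.

Choose a fully normalized $R$ of largest order such that $\Aut_\E(R)$ is not a $p$-group. Then $R<Q$. Its automorphisms in $\E$ extend to $RC_Q(R)$, so $R$ is centric. Put $O=\Out_\E(R)$. Let $U$ be a nontrivial subgroup of its Sylow $p$-subgroup $N_Q(R)/R$. By the extension axiom, the elements of $N_O(U)$ come from automorphisms of the inverse image of $U$ in $N_Q(R)$. By the choice of $R$, the group $N_O(U)$ is a $p$-group.

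Frobenius' theorem now gives a normal $p$-complement $O_1\neq1$ of $O$, on which every nontrivial $p$-element acts without nontrivial fixed points. So $O$ is a Frobenius group with kernel $O_1$. A nontrivial irreducible character of $O_1$ induces to an irreducible character of $O$ of defect zero. Hence $\mathbf{z}(kO)\geq1$.
\end{proof}

\begin{Prop}\label{nilpotent}
Let $p$ be odd and $0\neq x\in\V$. Then $B_x$ is nilpotent if and only if $B'_x$ is nilpotent.
\end{Prop}

\begin{proof}
If $(E_0,e_0)\leq(E_1,e_1)$ are elementary abelian pairs and $e_0$ is nilpotent, then $e_1$ is nilpotent. So the points at which the local block of $B$ is not nilpotent form a finite union of sets $\pi_{E_1,e_1}(V_{E_1})$. This is a closed subset of $\V$.

Suppose that $B_x$ is nilpotent and $B'_x$ is not. Above the $b'$-Brauer pair of $x$, choose a pair $(E'_1,e'_1)$ as in Lemma \ref{weights}. The image of $V_{E'_1}$ in $\V$ is irreducible and contains $x$. At a general point $x_1$ of this image, $B_{x_1}$ is therefore nilpotent, while $B'_{x_1}=kC_{G'}(E'_1)e'_1$. Thus $l(B_{x_1})=1$ and $l(B'_{x_1})\geq2$. This contradicts Lemma \ref{numbers}. The converse follows by symmetry.
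\end{proof}

\begin{Thm}\label{general}
Let $p$ be odd, and let $B$ and $B'$ be blocks which are stably equivalent of Morita type. Suppose that the fusion system $C_\F(\Omega_1(Z(D)))$ is nilpotent. Then
$$kD\cong kD'.$$
The hypothesis holds whenever the hyperfocal subgroup of $B$ is abelian.
\end{Thm}

\begin{proof}
Put $E=\Omega_1(Z(D))$, and let $x$ come from a point of $V_E^+$. Then $B_x$ is nilpotent with defect group $D$. By Proposition \ref{nilpotent} and Theorem \ref{main}, we have $kD\cong kQ'$ for a subgroup $Q'$ of $D'$. Since $|D|=|D'|$, this subgroup is $D'$.

Now suppose that the hyperfocal subgroup of $\F$ is abelian. Let $H$ be the hyperfocal subgroup of $\E=C_\F(E)$. It is an abelian normal subgroup of $D$. The subsystem $O^p(\E)$ is a saturated fusion system on $H$, and it contains all $p'$-automorphisms in $\E$ of subgroups of $H$ (\cite[Theorem I.7.4]{AKO}). As $H$ is abelian, these are restrictions of elements of the $p'$-group $K=\Aut_{O^p(\E)}(H)$.

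Let $R\leq D$, and let $\sigma\in\Aut_\E(R)$ be a $p'$-element. Then $[R,\sigma]\leq H$, and
$$[R,\sigma]=[[R,\sigma],\sigma]\leq[H,K].$$
These subgroups generate $H$. So $H=[H,K]$, and $C_H(K)=1$ by coprime action. But $K$ centralizes $H\cap E$, which is nontrivial if $H$ is. Hence $H=1$, and $\E$ is nilpotent.
\end{proof}

\section{A family of metacyclic groups}

We end with an example in which the order, the exponent and the rank give no information. Let $p$ be odd. For $1\leq s\leq m$, put
$$D_s=\langle a,c\mid a^{p^m}=c^{p^m}=1,\ cac^{-1}=a^{1+p^s}\rangle.$$
These $m$ groups all have order $p^{2m}$, exponent $p^m$ and rank $2$. Each is the defect group of a non-nilpotent block: extend $D_s$ by the automorphism $a\mapsto a^{-1}$, $c\mapsto c$. Navarro and Sambale \cite{NS} showed that the Morita class of a block over a valuation ring determines such a defect group.

The subgroup $\Omega_1(D_s)=\langle a^{p^{m-1}},c^{p^{m-1}}\rangle$ is central, so Corollary \ref{pcentral} applies. Let $B$ have defect group $D_s$, and let $B'$ be any block which is stably equivalent of Morita type to $B$ over $k$. Then $kD'\cong kD_s$. The largest commutative quotient of this algebra has dimension $p^{m+s}$, which determines $s$. In particular, blocks with defect groups $D_s$ for different values of $s$ are never stably equivalent of Morita type.

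\end{document}
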